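\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Jordan blocks of Pollicott--Ruelle resonances on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that finitely many non-real first band resonances of a closed hyperbolic surface can be unfolded into arbitrary matrices by a conformal perturbation, while the expansion rates of the geodesic flow change by an arbitrarily smaller amount. As a corollary, every Jordan type occurs for the geodesic flow of some closed negatively curved surface, and for every $k$ there is such a flow with a correlation function equal to $t^{k-1}e^{-\alpha t}\cos(\omega t)$ up to an exponentially smaller error.
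\end{abstract}

\tableofcontents

\section{Introduction}
Pollicott \cite{Po} and Ruelle \cite{Ru} introduced resonances to describe the decay of correlations of hyperbolic flows. For a smooth Anosov flow they are the eigenvalues of the generator on suitable spaces of distributions \cite{BL,FS,DZ}. For a contact Anosov flow, Tsujii \cite{Ts} and Nonnenmacher and Zworski \cite{NZ} showed that a correlation function is a finite sum of terms $t^{i}e^{zt}$, where $z$ is a resonance, plus an exponentially small remainder. The generator is not self-adjoint on these spaces, and the powers of $t$ come from its Jordan blocks.

Let $M$ be a closed, connected, oriented surface with a metric of negative curvature, and let $X$ generate its geodesic flow. When the metric is hyperbolic, the resonances are known completely, by the work of Flaminio and Forni \cite{FF}, Dyatlov, Faure and Guillarmou \cite{DFG}, and Guillarmou, Hilgert and Weich \cite{GHW}; see also Faure \cite{Fa}. An eigenvalue $\frac14+r^2$ of the Laplacian, with $r>0$, gives the resonances $-\frac12\pm ir$. Non-trivial Jordan blocks occur only when $\frac14$ is an eigenvalue. They have size two and lie on the real axis.

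Much less is known in variable curvature, and the following problem remains.
\begin{question}
Which Jordan types occur for the geodesic flow of a closed negatively curved surface? In particular, can arbitrarily high powers of $t$ appear in the expansion of correlations?
\end{question}

To our knowledge, no such flow was known to have a Jordan block of size greater than two, or a non-trivial block at a non-real resonance. The closest examples concern other operators. Ceki\'c and Paternain \cite{CP} found a Jordan block at zero for the action on $1$-forms of a time change of a hyperbolic geodesic flow. Humbert and Tao \cite{HT} found Jordan blocks at zero for a twisted flow on hyperbolic surfaces having the eigenvalue $\frac14$. For blocks of size two for expanding maps, see \cite{BKL}.

Two numbers decide whether a resonance appears in the expansion of correlations. The \textbf{minimal} and \textbf{maximal expansion rates} of the geodesic flow $\varphi_t$ are
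\[
\gamma_{\min}=\lim_{t\to\infty}\frac1t\inf\log\|d\varphi_t|_{E_u}\|,\qquad
\gamma_{\max}=\lim_{t\to\infty}\frac1t\sup\log\|d\varphi_t|_{E_u}\|,
\]
where $E_u$ is the unstable bundle. Both equal $1$ for a hyperbolic metric. The \textbf{first band} is the strip $-\gamma_{\max}/2\le\re z\le-\gamma_{\min}/2$; see Faure and Tsujii \cite{FT}. The finite sum in the expansion only contains resonances to the right of this strip.

We show that, to first order, the non-real resonances of a hyperbolic metric can be moved freely and independently of the band.

\begin{maintheorem}
Let $(M,g_0)$ be a closed hyperbolic surface. Let $0<r_1<\dots<r_N$ be such that $\frac14+r_j^2$ is an eigenvalue of the Laplacian, of multiplicity $m_j$. Put $z_j=-\frac12+ir_j$, and let $D_j$ be a closed disc centered at $z_j$ which contains no other resonance of $g_0$.

For any complex matrices $A_j$ of size $m_j\times m_j$ and any $\eta>0$, there is a smooth family $g_\eps$, $0\le\eps<\eps_0$, of negatively curved metrics conformal to $g_0$ and starting at $g_0$, with the following properties.
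\begin{enumerate}
\item On the sum of the resonant spaces of $g_\eps$ at the resonances in $D_j$, the generator $-X$ is conjugate to $z_jI+\eps A_j$.
\item $1-\eta\eps\le\gamma_{\min}(g_\eps)\le\gamma_{\max}(g_\eps)\le1+\eta\eps$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
The hyperbolic metric is arbitrary, and no independence assumption is made on its eigenfunctions. Since $\eta$ does not depend on the $A_j$, the resonances can be pushed out of the first band.
\end{remark}

The proof is a transversality argument of the kind used by Colin de Verdi\`ere \cite{CdV} for eigenvalues of the Laplacian. As in the work of Ceki\'c, Delarue, Dyatlov and Paternain \cite{CDDP} on the resonance zero in dimension three, the first variation under a conformal change is given by products of resonant and co-resonant states, projected to $M$. In our setting these products are the Patterson--Sullivan distributions of Anantharaman and Zelditch \cite{AZ}. The main step, Proposition \ref{key}, shows that no non-trivial combination of the first variations is represented by an invariant measure. We prove it by rescaling the space of geodesics around one of its points and using mixing to study the limit.

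Applying the theorem to symmetric surfaces answers both parts of the question.

\begin{corollary}\label{jordan}
Let $k\ge1$. Every closed hyperbolic surface has a cover $M$ of degree less than $4k^2$ on which the following metrics exist, arbitrarily $C^\infty$-close to the hyperbolic one.
\begin{enumerate}
\item For every nilpotent $k\times k$ matrix $J$, a metric with a non-real resonance $z$ such that $\re z>-\gamma_{\min}/2$ and $-X-z$ is conjugate to $J$ on the resonant space at $z$.
\item A metric for which there are real smooth functions $F_1,F_2$ on the unit tangent bundle and constants $\omega>0$ and $0<\alpha<\beta$ such that
\[
\int (F_1\circ\varphi_{-t})\,F_2\,d\mu=t^{k-1}e^{-\alpha t}\cos(\omega t)+O(e^{-\beta t})\qquad(t\to+\infty),
\]
where $\mu$ is the Liouville measure.
\end{enumerate}
\end{corollary}

Only finitely many resonances lie in any half-plane $\re z\ge-\beta$ with $\beta<\gamma_{\min}/2$. In constant curvature all of them are real. This fails under arbitrarily small perturbations, in every genus.

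\begin{corollary}\label{many}
For every closed hyperbolic surface and every $N$, there are arbitrarily $C^\infty$-small conformal perturbations with at least $N$ distinct non-real resonances in $\re z>-\gamma_{\min}/2$.
\end{corollary}

\begin{remark}
The genus in Corollary \ref{jordan} grows with $k$; it can be taken to be at most $4k^2$. We do not know whether the size of Jordan blocks is unbounded in a fixed genus. We also do not claim that $z$ is the rightmost non-zero resonance: the functions $F_1$ and $F_2$ are chosen to isolate it.
\end{remark}

\section{Geodesic flow on a hyperbolic surface}
Let $M=\Gamma\backslash\mathbb H^2$ be a closed hyperbolic surface and let $G={\rm PSL}(2,\R)$. We identify the unit tangent bundle $SM$ with $\Gamma\backslash G$. The Liouville probability measure $\mu$ is then invariant under right translations, and we use it to regard functions and measures as distributions. All pairings are bilinear. Functions on $M$ are identified with their pullbacks to $SM$.

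\subsection{Invariant vector fields}
The matrices
\[
X=\begin{pmatrix}\frac12&0\\0&-\frac12\end{pmatrix},\qquad
U_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
U_-=\begin{pmatrix}0&0\\1&0\end{pmatrix}
\]
define divergence free vector fields on $SM$. We write $a_t=e^{tX}$ and $n_\pm(x)=e^{xU_\pm}$. The geodesic flow is $\varphi_t(h)=ha_t$, the field $U_+$ is stable and $U_-$ is unstable. Set
\[
H=\tfrac12(U_++U_-),\qquad V=\tfrac12(U_--U_+).
\]
The field $V$ generates the rotation of the fibers, and $[V,X]=H$, $[V,H]=-X$. The \textbf{flip} $\iota(h)=he^{\pi V}$ reverses unit vectors. It preserves $\mu$ and $V$, and sends $X$, $H$, $U_\pm$ to $-X$, $-H$, $-U_\mp$.

The \textbf{Casimir operator}
\[
\Omega=X^2+H^2-V^2=U_+U_-+X^2-X
\]
is formally symmetric and commutes with right translations. On functions on $M$ it equals $X^2+H^2=\Delta$, where $\Delta={\rm div}\circ{\rm grad}$.

\subsection{Coordinates on the space of geodesics}
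For $(x,y)$ in the square $\mathcal Q=(-1,1)^2$, let
\[
\kappa(x,y)=(1-xy)^{-1/2}\begin{pmatrix}1&x\\y&1\end{pmatrix}.
\]
For each $h\in SM$, the map $(x,y,t)\mapsto h\kappa(x,y)a_t$ is a local diffeomorphism from $\mathcal Q\times\R$ to $SM$. If $\kappa(x,y)a_t=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, then
\[
x=\frac bd,\qquad y=\frac ca,\qquad a^2=\frac{e^t}{1-xy},\qquad d^2=\frac{e^{-t}}{1-xy}.
\]
The flow of $U_+$ fixes the first column and the flow of $U_-$ fixes the second. Hence
\begin{equation}\label{coord}
U_+x=d^{-2},\qquad U_+y=U_+a=0,\qquad U_-x=0,\qquad U_-y=a^{-2}.
\end{equation}

\begin{definition}
A distribution $W$ on $SM$ is \textbf{invariant} if $XW=0$. In that case its pullback to $\mathcal Q\times\R$ does not depend on $t$, and we denote by $W_h(x,y)=W(h\kappa(x,y))$ the resulting distribution on $\mathcal Q$.
\end{definition}

By (\ref{coord}), an invariant distribution satisfies
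\begin{equation}\label{casimir}
(\Omega W)_h=(1-xy)^2\,\partial_x\partial_yW_h .
\end{equation}

\subsection{Invariant distributions with zero projection}
The next lemma rests on the description of the wavefront set of fiberwise holomorphic invariant distributions, due to Bohr, Lefeuvre and Paternain \cite{BLP} and to Guillarmou, Lefeuvre and Paternain \cite{GLP}. We include the short proof of the case we need. Let $(\xi_1,\xi_2)$ be the variables dual to $(x,y)$.

\begin{lemma}\label{quadrant}
Let $W$ be an invariant distribution such that $\iota^*W=W$ and $\langle W,f\rangle=0$ for all $f\in C^\infty(M)$. Then $\WF(W_h)\subset\{\xi_1\xi_2\le0\}$ for every $h\in SM$.
\end{lemma}
\begin{proof}
Expand $W$ in Fourier modes along the fibers, the $k$-th mode being an eigendistribution of $V$ with eigenvalue $ik$. The odd modes vanish because $\iota^*W=W$, and the mode $0$ vanishes by the other hypothesis. So $W=W^++W^-$, where $W^+$ has only modes $k\ge2$ and $W^-$ has only modes $k\le-2$.

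Since $[V,X\mp iH]=\pm i(X\mp iH)$, the field $X$ shifts modes by $\pm1$. Thus $XW^+$ has only positive modes and $XW^-$ has only negative ones. Their sum is zero, so $W^+$ and $W^-$ are both invariant.

Taking the Fourier transform in a local trivialization of the circle bundle shows that every covector $\zeta\in\WF(W^+)$ satisfies $\zeta(V)\ge0$. Let $(x,y;\xi_1,\xi_2)\in\WF(W^+_h)$. For every $t$, the covector $\zeta=\xi_1dx+\xi_2dy$ at the point $(x,y,t)$ belongs to $\WF(W^+)$. By (\ref{coord}),
\[
0\le2\zeta(V)=(1-xy)(\xi_2e^{-t}-\xi_1e^{t}).
\]
Letting $t\to\pm\infty$ gives $\xi_1\le0\le\xi_2$. For $W^-$ the inequalities are reversed.
\end{proof}

\section{Pollicott--Ruelle resonances}
This section collects the results on resonances that we use.

\subsection{Resonances and correlations}
Let $X$ generate the geodesic flow of a negatively curved metric on $M$. For $\re z>0$, the resolvent $(X+z)^{-1}$ is given by
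\[
R(z)F=\int_0^\infty e^{-zt}\,F\circ\varphi_{-t}\,dt .
\]
By \cite{BL,FS,DZ}, it extends meromorphically to $\C$ as a family of operators from $C^\infty(SM)$ to $\mathcal D'(SM)$.

\begin{definition}
The poles of $R$ are the \textbf{resonances}. The residue $\Pi_z$ at a resonance $z$ has finite rank, and its range $\Res(z)$ is the \textbf{resonant space}. The operator $-X-z$ is nilpotent on $\Res(z)$, and its Jordan blocks are the \textbf{Jordan blocks} of $z$.
\end{definition}

The $\Pi_z$ are the spectral projectors of $-X$ on anisotropic Sobolev spaces, in which smooth functions are dense. In particular $\Pi_z\Pi_{z'}=0$ for $z\ne z'$. The elements of $\Res(z)$ have wavefront set in the annihilator $E_u^*$ of $\R X\oplus E_u$, and $\Pi_z$ extends by duality to all distributions with wavefront set in $E_u^*$.

\begin{theorem}[Tsujii \cite{Ts}, Nonnenmacher--Zworski {\cite[Corollary 5]{NZ}}]\label{expansion}
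Let $\beta<\gamma_{\min}/2$. There are finitely many resonances with $\re z\ge-\beta$, and for all smooth $F_1,F_2$,
\[
\int(F_1\circ\varphi_{-t})F_2\,d\mu=\sum_{\re z\ge-\beta}\langle e^{-tX}\Pi_zF_1,F_2\rangle+O(e^{-\beta t}).
\]
\end{theorem}

\subsection{The first band in constant curvature}
\begin{theorem}[Dyatlov--Faure--Guillarmou \cite{DFG}; see also \cite{GHW}]\label{firstband}
Let $M$ be hyperbolic and let $s$ be non-real with $\re s=\frac12$. The dimension of $\Res(-s)$ is the multiplicity of $s(1-s)$ as an eigenvalue of $-\Delta$. Every $u\in\Res(-s)$ satisfies
\[
Xu=su,\qquad U_-u=0 .
\]
\end{theorem}

Let $u,u'\in\Res(-s)$ and put $v=\iota^*u'$. Then $Xv=-sv$ and $U_+v=0$. The wavefront sets of $u$ and $v$ lie in two line bundles which meet only in the zero section. So the product $uv$ is well defined and obeys the Leibniz rule. It is an invariant distribution.

\subsection{Perturbation of resonances}
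\begin{theorem}[Guedes Bonthonneau {\cite[Theorem 1 and Section 3]{Bon}}]\label{perturb}
Let $X_q$ be a smooth family of smooth Anosov vector fields on a closed manifold, with $q$ near $0\in\R^d$. Let $D$ be a closed disc whose boundary contains no resonance of $X_0$. For $q$ close to $0$, no resonance of $X_q$ lies on $\partial D$, and the total dimension of the resonant spaces in $D$ is constant. The resolvents $R_q(z)$, $z\in\partial D$, are locally uniformly bounded on any given finite number of consecutive members of a scale of anisotropic Sobolev spaces that does not depend on $q$.
\end{theorem}

The statements in \cite{Bon} are written for one parameter, but the spaces and the estimates there are uniform over a $C^\infty$-neighborhood of $X_0$. A first order differential operator moves one step down the scale. The resolvent identity therefore shows that $R_q(z):C^\infty\to\mathcal D'$ is smooth in $q$, with
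\begin{equation}\label{dR}
\partial_qR_q(z)=-R_q(z)\,(\partial_qX_q)\,R_q(z).
\end{equation}

\section{Conformal variation of a resonance}
From now on $g_0$ is a hyperbolic metric on $M$. In this section we represent the generator near a non-real first band resonance by a complex symmetric matrix, and we compute its derivative.

For a real function $f\in C^\infty(M)$, we identify the unit tangent bundle of $e^{2f}g_0$ with $SM$ by rescaling vectors. The geodesic vector field, the Liouville measure (up to normalization) and the curvature become
\begin{equation}\label{conformal}
X_f=e^{-f}\bigl(X+(Hf)V\bigr),\qquad \mu_f=e^{2f}\mu,\qquad K_f=-e^{-2f}(1+\Delta f).
\end{equation}
The flip preserves $\mu_f$ and reverses $X_f$. For $\re z>0$, the change of variables $h\mapsto\varphi_t(\iota h)$ then gives
\begin{equation}\label{symmetry}
\int R_f(z)F\cdot\iota^*F'\,d\mu_f=\int R_f(z)F'\cdot\iota^*F\,d\mu_f
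\end{equation}
for smooth $F$ and $F'$. The identity extends to all $z$ by meromorphic continuation.

Let $s$ be non-real with $\re s=\frac12$, and assume that $\Res(-s)$ has dimension $m>0$ for $g_0$. Write $\Pi=\Pi_{-s}$. By (\ref{symmetry}), the transpose of $\Pi$ is $\iota^*\Pi\iota^*$. Hence, for every distribution $u$ with wavefront set in $E_u^*$,
\begin{equation}\label{transpose}
\langle\Pi u,\iota^*F\rangle=\int u\cdot\iota^*\Pi F\,d\mu .
\end{equation}
It follows that $(u,u')\mapsto\int u\cdot\iota^*u'\,d\mu$ is a non-degenerate symmetric bilinear form on $\Res(-s)$. We fix an orthonormal basis $u_1,\dots,u_m$ for this form and smooth functions $F_a$ with $\Pi F_a=u_a$. Let ${\rm Sym}_m(\C)$ denote the space of complex symmetric $m\times m$ matrices.

\begin{definition}
The \textbf{variation matrix} of a function $f\in C^\infty(M)$ is the element $L_s(f)$ of ${\rm Sym}_m(\C)$ with entries
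\[
L_s(f)_{ab}=\bigl\langle u_a\cdot\iota^*u_b,\ (\tfrac12\Delta-s)f\bigr\rangle .
\]
\end{definition}

\begin{proposition}\label{variation}
Let $f_1,\dots,f_d$ be real smooth functions on $M$, and let $X_q$ be the geodesic vector field of $e^{2\sum q_if_i}g_0$. Let $D$ be a closed disc centered at $-s$ containing no other resonance of $g_0$. There is a smooth map $q\mapsto Z(q)\in{\rm Sym}_m(\C)$, defined near $0$, such that $X_q$ is conjugate to $Z(q)$ on the sum of its resonant spaces in $D$, and
\[
Z(0)=sI,\qquad\partial_{q_i}Z(0)=L_s(f_i).
\]
\end{proposition}
\begin{proof}
Let $\Pi_q=\frac1{2\pi i}\oint_{\partial D}R_q(z)\,dz$. Since $(X_q+z)R_q(z)=I$,
\begin{equation}\label{contour}
(X_q-s)\Pi_q=-\frac1{2\pi i}\oint_{\partial D}(z+s)R_q(z)\,dz .
\end{equation}
With $\mu_q$ the measure given by (\ref{conformal}), define
\[
B_{ab}(q)=\int\Pi_qF_a\cdot\iota^*F_b\,d\mu_q,\qquad
C_{ab}(q)=\int(X_q-s)\Pi_qF_a\cdot\iota^*F_b\,d\mu_q .
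\]
These matrices are smooth in $q$ by Theorem \ref{perturb}, and symmetric by (\ref{symmetry}). We have $B(0)=I$ and $C(0)=0$. For small $q$ the matrix $B$ is invertible and $\Pi_q$ has rank $m$, so the $\Pi_qF_a$ form a basis of its range. In this basis $X_q-s$ has matrix $B^{-1}C$. We set
\[
Z=sI+B^{-1/2}CB^{-1/2},
\]
where the square root is given by its power series at $I$. This matrix is symmetric and conjugate to $sI+B^{-1}C$. Its derivative at $0$ is that of $C$.

Fix $f=f_i$ and write $\dot X=\partial_{q_i}X_q|_{q=0}=-fX+(Hf)V$. By Theorem \ref{firstband}, the pole of $R_0$ at $-s$ is simple. By (\ref{dR}), the derivative of (\ref{contour}) at $q=0$ is therefore $\Pi\dot X\Pi$. The operator (\ref{contour}) vanishes at $q=0$, so the derivative of $\mu_q$ does not contribute. Using (\ref{transpose}) and writing $u=u_a$, $v=\iota^*u_b$, we obtain
\[
\partial_{q_i}C_{ab}(0)=\int(\dot Xu)\,v\,d\mu .
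\]
Now $Xu=su$ and $Vu=-\frac12U_+u$. As $U_+v=0$, an integration by parts gives
\[
\int(\dot Xu)\,v\,d\mu=\bigl\langle uv,\ -sf+\tfrac12U_+Hf\bigr\rangle .
\]
Finally, $U_+=H-V$ and $VHf=-Xf$, so
\[
U_+Hf=H^2f+Xf=\Delta f+X(f-Xf).
\]
The last term pairs to zero with the invariant distribution $uv$.
\end{proof}

\section{Rescaling of products of resonant states}
In this section we prove that the entries of the variation matrices are linearly independent, even modulo invariant measures. Near a given geodesic, the product $uv$ splits into a distribution in each endpoint. At scale $\delta$ it has size $\delta^{-1}$, while a measure has bounded size on average.

\subsection{Restriction to horocycles}
Let $s$ be non-real with $\re s=\frac12$. Let $u,u'\in\Res(-s)$ and $v=\iota^*u'$. By Theorem \ref{firstband},
\begin{equation}\label{equivariance}
u(ha_tn_-(y))=e^{st}u(h),\qquad v(ha_tn_+(x))=e^{-st}v(h).
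\end{equation}
So for each $h\in SM$ we can define distributions on $\R$ by
\[
T^u_h(x)=u(hn_+(x)),\qquad \widetilde T^v_h(y)=v(hn_-(y)).
\]

\begin{lemma}\label{injective}
The families $(T^u_h)_{h\in SM}$ and $(\widetilde T^v_h)_{h\in SM}$ are bounded in the space of tempered distributions. For a Schwartz function $\psi$, the functions
\[
h\mapsto\langle T^u_h,\psi\rangle,\qquad h\mapsto\langle\widetilde T^v_h,\psi\rangle
\]
are smooth on $SM$. If $\psi\neq0$, the first is identically zero only when $u=0$, and the second only when $v=0$.
\end{lemma}
\begin{proof}
Let $\mathcal I$ be the space of smooth functions $F$ on $G$ with $F(ha_tn_-(y))=e^{(1-s)t}F(h)$, on which $G$ acts by left translation. This is the space of smooth vectors of a spherical unitary principal series, so it has no proper non-zero closed invariant subspace \cite[Chapter II]{Kn}.

Lift $u$ to $G$. By (\ref{equivariance}), the product $uF$ is a distributional density on the projective line, the quotient of $G$ by the lower triangular subgroup. Integration over this line defines a $G$-invariant pairing $\langle u,F\rangle$. In the chart $x\mapsto n_+(x)$, a Schwartz function $\psi$ extends to an element $F_\psi\in\mathcal I$ which vanishes to infinite order at the missing point. The map $\psi\mapsto F_\psi$ is continuous and injective, and
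\[
\langle T^u_h,\psi\rangle=\langle u(h\,\cdot),F_\psi\rangle .
\]
The right-hand side is smooth in $h$. Since $\Gamma\backslash G$ is compact, it is bounded by a fixed seminorm of $\psi$.

The map sending $F\in\mathcal I$ to the function $h\mapsto\langle u(h\,\cdot),F\rangle$ is continuous and $G$-equivariant. It is non-zero if $u\ne0$, and is then injective by irreducibility. This proves the statements about $u$. Those about $v$ follow from the identity $\widetilde T^v_h(y)=T^{u'}_{\iota h}(-y)$.
\end{proof}

We can factor $\kappa(x,y)$ as $n_+(x)a_\ell\,n_-(\ast)$ and as $n_-(y)a_{-\ell}\,n_+(\ast)$, where $e^\ell=1-xy$. Thus (\ref{equivariance}) gives
\[
(uv)_h(x,y)=(1-xy)^{2s}\,T^u_h(x)\,\widetilde T^v_h(y).
\]
Let $\delta=e^{-\tau}$. Then $n_+(\delta x)=a_{-\tau}n_+(x)a_\tau$ and $n_-(\delta y)=a_\tau n_-(y)a_{-\tau}$. Using (\ref{equivariance}) again, we get the \textbf{rescaling formula}
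\begin{equation}\label{rescale}
(uv)_h(\delta x,\delta y)=\delta^{-1}e^{2i\tau\im s}\,(1-\delta^2xy)^{2s}\,T^u_{ha_{-\tau}}(x)\,\widetilde T^v_{ha_\tau}(y).
\end{equation}

\subsection{Independence modulo invariant measures}
\begin{proposition}\label{key}
Let $s_1,\dots,s_n$ be distinct non-real numbers with real part $\frac12$. For each $j$, let $(u^j_a)$ be a basis of $\Res(-s_j)$, let $Q^j$ be a complex symmetric matrix, and put
\[
w_j=\sum_{a,b}Q^j_{ab}\,u^j_a\cdot\iota^*u^j_b .
\]
Suppose that there is a flow-invariant finite complex measure $\nu$ on $SM$ such that
\begin{equation}\label{relation}
\sum_j\bigl\langle w_j,(\tfrac12\Delta-s_j)f\bigr\rangle=\int(\tfrac12\Delta-1)f\,d\nu\qquad\text{for all }f\in C^\infty(M).
\end{equation}
Then every $Q^j$ is zero.
\end{proposition}
\begin{proof}
Replacing $\nu$ by its average with $\iota_*\nu$, we may assume that $\nu$ is invariant under the flip. So are the $w_j$, because the $Q^j$ are symmetric. Define
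\[
Y=\sum_jw_j-\nu,\qquad Y'=\sum_js_jw_j-\nu,\qquad W=\tfrac12\Omega Y-Y' .
\]
The distribution $W$ is invariant under the flow and the flip. By (\ref{relation}) it annihilates $C^\infty(M)$. Hence Lemma \ref{quadrant} applies to $W$.

\medskip\noindent\textit{Step 1: test functions which do not see $W$.}
Choose a non-zero Schwartz function $\psi$ whose Fourier transform is supported in $[1,2]$. Choose $\sigma\in C_c^\infty((-1,1))$ equal to $1$ near $0$. For $\delta=e^{-\tau}$, set
\[
\Psi_\delta(x,y)=\delta^{-2}\sigma(x)\sigma(y)\,\psi(x/\delta)\psi(y/\delta),\qquad
I_\delta(h)=\bigl\langle(1-xy)^{-2}W_h,\Psi_\delta\bigr\rangle,
\]
where the pairing on $\mathcal Q$ is taken with respect to $dx\,dy$.

By Lemma \ref{quadrant}, the Fourier transform of $\sigma(x)\sigma(y)(1-xy)^{-2}W_h$ decreases rapidly on every closed subcone of $\{\xi_1\xi_2>0\}$. The Fourier transform of $\delta^{-2}\psi(x/\delta)\psi(y/\delta)$ is uniformly bounded and supported in $[\delta^{-1},2\delta^{-1}]^2$. Therefore
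\begin{equation}\label{small}
I_\delta(h)\to0\quad\text{as }\delta\to0,\quad\text{for every }h\in SM.
\end{equation}

\medskip\noindent\textit{Step 2: the leading term of $I_\delta$.}
By (\ref{casimir}),
\begin{equation}\label{split}
2I_\delta(h)=\langle Y_h,\partial_x\partial_y\Psi_\delta\rangle-2\bigl\langle Y'_h,(1-xy)^{-2}\Psi_\delta\bigr\rangle .
\end{equation}

We first consider the terms containing $\nu$. For $\Psi\in C_c^\infty(\mathcal Q)$, the function $h\mapsto\langle\nu_h,\Psi\rangle$ is the average, with weight $\Psi$, of right translates of $\nu$. Its norm in $L^1(\mu)$ is therefore at most $\|\Psi\|_{L^1}|\nu|(SM)$. We have $\|\Psi_\delta\|_{L^1}=O(1)$ and $\|\partial_x\partial_y\Psi_\delta\|_{L^1}=O(\delta^{-2})$. So the contribution of $\nu$ to (\ref{split}) is $O(\delta^{-2})$ in $L^1(\mu)$.

Next consider one product $uv$, with parameter $s$. As $\delta\to0$,
\[
(1-\delta^2xy)^{2s}\,\partial_x\partial_y\bigl(\sigma(\delta x)\sigma(\delta y)\psi(x)\psi(y)\bigr)\longrightarrow\psi'(x)\psi'(y)
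\]
in the Schwartz space of $\R^2$. The rescaling formula (\ref{rescale}) and the boundedness in Lemma \ref{injective} give, uniformly in $h$,
\[
\delta^3\bigl\langle(uv)_h,\partial_x\partial_y\Psi_\delta\bigr\rangle
=e^{2i\tau\im s}\,\langle T^u_{ha_{-\tau}},\psi'\rangle\,\langle\widetilde T^v_{ha_\tau},\psi'\rangle+o(1).
\]
The same argument shows that $\langle(uv)_h,(1-xy)^{-2}\Psi_\delta\rangle=O(\delta^{-1})$, uniformly in $h$.

Let $\omega_j=2\im s_j$ and $v^j_b=\iota^*u^j_b$. Define smooth functions on $SM\times SM$ and on $SM$ by
\[
P_j(h,h')=\sum_{a,b}Q^j_{ab}\,\langle T^{u^j_a}_{h},\psi'\rangle\,\langle\widetilde T^{v^j_b}_{h'},\psi'\rangle,\qquad
S_\tau(h)=\sum_je^{i\omega_j\tau}P_j(ha_{-\tau},ha_\tau).
\]
We have shown that $2\delta^3I_\delta-S_\tau\to0$ in $L^1(\mu)$. By (\ref{small}), $S_\tau$ tends to $0$ in measure. Since it is uniformly bounded, it tends to $0$ in $L^2(\mu)$.

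\medskip\noindent\textit{Step 3: mixing.}
Each $P_j\overline{P_l}$ is a finite sum of products of a function of $h$ and a function of $h'$. Since the geodesic flow is mixing,
\[
\int(P_j\overline{P_l})(ha_{-\tau},ha_\tau)\,d\mu(h)\longrightarrow c_{jl}:=\iint P_j\overline{P_l}\,d\mu\,d\mu
\]
as $\tau\to+\infty$. Expanding $\|S_\tau\|_{L^2}^2$, we find
\[
\sum_{j,l}c_{jl}\,e^{i(\omega_j-\omega_l)\tau}\longrightarrow0 .
\]
The $\omega_j$ are distinct, so averaging over $\tau$ gives $\sum_jc_{jj}=0$. Hence every $P_j$ is identically zero.

Since $\psi'\ne0$, Lemma \ref{injective} shows that for fixed $j$ the functions $h\mapsto\langle T^{u^j_a}_h,\psi'\rangle$ are linearly independent. So are the functions $h'\mapsto\langle\widetilde T^{v^j_b}_{h'},\psi'\rangle$. Thus $P_j=0$ forces $Q^j=0$.
\end{proof}

\section{Proof of main results}
\subsection{Proof of Main Theorem}
Put $s_j=-z_j$. We regard $E=\bigoplus_{j=1}^N{\rm Sym}_{m_j}(\C)$ as a real vector space, and consider the real linear map
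\[
L:C^\infty(M,\R)\to E,\qquad L(f)=\bigl(L_{s_1}(f),\dots,L_{s_N}(f)\bigr).
\]
The effect of $f$ on the expansion rates will be controlled by the seminorm
\[
\|f\|_*=\inf_{b\in C^\infty(SM,\R)}\bigl\|(\tfrac12\Delta-1)f-Xb\bigr\|_\infty .
\]

\begin{lemma}\label{onto}
For every $\eta>0$, the map $L$ sends $\{f:\|f\|_*<\eta\}$ onto $E$.
\end{lemma}
\begin{proof}
The image is convex and symmetric. If it is not all of the finite-dimensional space $E$, some non-zero real linear form $\Lambda$ is bounded on it. By homogeneity there is a constant $c$ with $|\Lambda(L(f))|\le c\|f\|_*$ for all $f$. Therefore
\[
(\tfrac12\Delta-1)f-Xb\longmapsto\Lambda(L(f))
\]
is a well-defined linear form on a subspace of $C(SM,\R)$, and it is bounded for the sup norm. By the Hahn--Banach theorem it is represented by a finite signed measure $\nu$. Taking $f=0$ shows that $\nu$ is flow-invariant. Taking $b=0$ gives
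\[
\Lambda(L(f))=\int(\tfrac12\Delta-1)f\,d\nu .
\]

Write $\Lambda(Y)=2\re\sum_j{\rm tr}(Q^jY^j)$, where the $Q^j$ are symmetric and not all zero. Define $w_j$ as in Proposition \ref{key}, using the bases chosen to define $L_{s_j}$. For real $f$, and then by linearity for complex $f$,
\[
\sum_j\Bigl(\bigl\langle w_j,(\tfrac12\Delta-s_j)f\bigr\rangle+\bigl\langle\overline{w_j},(\tfrac12\Delta-\overline{s_j})f\bigr\rangle\Bigr)=\int(\tfrac12\Delta-1)f\,d\nu .
\]
Complex conjugation maps $\Res(-s_j)$ onto $\Res(-\overline{s_j})$, and the $2N$ numbers $s_j,\overline{s_j}$ are distinct. Proposition \ref{key} then says that all $Q^j$ vanish, a contradiction.
\end{proof}

Every complex square matrix is conjugate to a symmetric one \cite[Section 4.4]{HJ}. So we may assume that $A=(A_1,\dots,A_N)$ belongs to $E$. By Lemma \ref{onto}, there is a real function $f_0$ with
\[
L(f_0)=-A,\qquad\|f_0\|_*<\eta/2,
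\]
and there are real functions $f_1,\dots,f_d$ whose images under $L$ form a basis of $E$.

Apply Proposition \ref{variation} to the conformal factors $\eps f_0+\sum_{i=1}^dq_if_i$ and to each disc $D_j$. We obtain a smooth map $Z(\eps,q)$ with values in $E$, such that $Z(0,0)=(s_1I,\dots,s_NI)$. The map
\[
(\eps,q)\longmapsto Z(\eps,q)-Z(0,0)+\eps A
\]
vanishes at the origin. There, its derivative in $\eps$ is zero and its derivative in $q$ is an isomorphism. By the implicit function theorem it vanishes along a smooth curve $q(\eps)=O(\eps^2)$. We set
\[
g_\eps=\exp\Bigl(2\eps f_0+2\sum_{i=1}^dq_i(\eps)f_i\Bigr)g_0 .
\]
This metric is negatively curved for small $\eps$. Let $X_\eps$ be its geodesic vector field. On the sum of the resonant spaces in $D_j$, the operator $-X_\eps$ is conjugate to $-(s_jI-\eps A_j)=z_jI+\eps A_j$. This is the first property.

It remains to estimate the expansion rates. Choose a smooth function $b$ such that $\theta=(\frac12\Delta-1)f_0-Xb$ satisfies $\|\theta\|_\infty<\eta/2$. By (\ref{conformal}), and because $X_\eps=X+O(\eps)$, the curvature of $g_\eps$ is
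\[
K_\eps=-1-2\eps(\tfrac12\Delta-1)f_0+O(\eps^2)=-1-2\eps(\theta+X_\eps b)+O(\eps^2).
\]
Let $\rho$ be the unstable solution of the Riccati equation
\[
X_\eps\rho+\rho^2+K_\eps=0 .
\]
It is a continuous function on $SM$, differentiable along the flow, with values between $\min\sqrt{-K_\eps}$ and $\max\sqrt{-K_\eps}$. The quantity $\log\|d\varphi_t|_{E_u}\|$ differs by a bounded amount from the integral of $\rho$ along the orbit segment of length $t$. Since $\rho=1+O(\eps)$ uniformly,
\[
\rho-1=\tfrac12(\rho^2-1)-\tfrac12(\rho-1)^2=\eps\theta+X_\eps\bigl(\eps b-\tfrac12\rho\bigr)+O(\eps^2).
\]
Averaging along long orbit segments shows that $\gamma_{\min}(g_\eps)$ and $\gamma_{\max}(g_\eps)$ differ from $1$ by at most $\eta\eps/2+O(\eps^2)$. The second property follows after decreasing $\eps_0$. \qed

\subsection{Proof of Corollary \ref{jordan}}
Let $M_0$ be a closed hyperbolic surface. Choose a prime $p$ with $k<p\le2k$. The affine group of the field with $p$ elements has order $p(p-1)<4k^2$. It is generated by two elements and has an irreducible complex representation of dimension $p-1\ge k$. Since $\pi_1(M_0)$ maps onto a free group of rank two, $M_0$ has a normal cover $M$ with this deck group.

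The deck group acts freely, so the isotypic component of this representation in $L^2(M)$ is infinite-dimensional. It therefore contains eigenfunctions with arbitrarily large eigenvalues. In particular $M$ has an eigenvalue $\frac14+r^2$, with $r>0$, of multiplicity $m\ge k$.

Apply the Main Theorem with $N=1$, $\eta=1$ and the $m\times m$ matrix $A_1=(I+J)\oplus0$. For small $\eps>0$, the number $z=-\frac12+\eps+ir$ is a resonance of $g_\eps$. On $\Res(z)$, the operator $-X-z$ is conjugate to $\eps J$, hence to $J$. Moreover
\[
\re z>-\tfrac12+\tfrac\eps2\ge-\tfrac12\gamma_{\min}(g_\eps).
\]
This proves the first statement.

For the second, take $J$ to be a single block of size $k$. Put $\alpha=\frac12-\eps$ and $\omega=r$, and fix $\beta$ with $\alpha<\beta<\gamma_{\min}/2$. Choose $u\in\Res(z)$ such that the distributions $e_l=(-X-z)^lu$, $0\le l<k$, form a basis of $\Res(z)$.

The sum of the projectors $\Pi_{z'}$ over $\re z'\ge-\beta$ maps $C^\infty(SM)$ onto the direct sum of their ranges. So there is a smooth $F$ with $\Pi_zF=u$ and $\Pi_{z'}F=0$ for all the other resonances $z'$ in this half-plane. Let $F_1=F+\overline F$. Since $z$ is not real, the $e_l$ and their conjugates are linearly independent. Hence there is a real smooth function $F_2$ with
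\[
\langle e_l,F_2\rangle=0\quad(l<k-1),\qquad\langle e_{k-1},F_2\rangle=\tfrac12(k-1)! .
\]
By Theorem \ref{expansion},
\begin{align*}
\int(F_1\circ\varphi_{-t})F_2\,d\mu&=2\re\Bigl(e^{zt}\sum_{l<k}\frac{t^l}{l!}\langle e_l,F_2\rangle\Bigr)+O(e^{-\beta t})\\
&=t^{k-1}e^{-\alpha t}\cos(\omega t)+O(e^{-\beta t}).
\end{align*}
This proves the second statement. \qed

\subsection{Proof of Corollary \ref{many}}
Choose $N$ distinct eigenvalues greater than $\frac14$, and apply the Main Theorem with $A_j=I$ and $\eta=1$. For small $\eps>0$, the $N$ numbers $-\frac12+\eps+ir_j$ are non-real resonances of $g_\eps$, while $-\gamma_{\min}(g_\eps)/2\le-\frac12+\frac\eps2$. \qed

\end{document}
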